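\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[capitalize]{cleveref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Ball}{\mathbb{B}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\diag}{diag}

\title{Convex bodies with $O(\sqrt n)$ concurrent normals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct smooth, positively curved convex bodies in $\R^n$ such that every point of $\R^n$ lies on the normals of at most $C\sqrt n$ boundary points, where $C$ is an absolute constant. The concurrent normals conjecture predicts a point on $2n$ normals. It therefore fails by a factor that grows like a power of the dimension.

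In addition, we show that for large $n$ there is an open set of smooth convex bodies with at most $(2-c)n$ concurrent normals, where $c>0$ is absolute. Both results come from controlling where the Riemannian Hessian of the distance function is singular.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{closest point problem} asks for the point of a given set that best approximates an input $y\in\R^n$. In this paper the set is the smooth boundary of a convex body $K\subset\R^n$, so the problem is
\begin{equation}\label{P}\tag{P}
\min_{x\in\partial K}\ \tfrac12|y-x|^2 .
\end{equation}
The critical points of \eqref{P} are the boundary points whose normal line passes through $y$. We denote their number by $N(K,y)$.

How simple can \eqref{P} be for all inputs at once? An ellipsoid with distinct axes has $N(K,y)\le 2n$ for every $y$, with equality at its center. The \emph{concurrent normals conjecture}, Problem A3 in \cite{CFG}, says that no body does better:
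\begin{quote}
\emph{Every convex body in $\R^n$ has an interior point that lies on the normals of at least $2n$ boundary points.}
\end{quote}
We study the growth with $n$ of $\min_K\sup_y N(K,y)$. Our starting point is the classical Hessian of the distance function, which Breiding and Vannieuwenhoven \cite{BV} use to analyze low-rank matrix recovery. There, the response of a critical point to a change of the input is read off from this Hessian, and it is unbounded exactly at centers of curvature. The same mechanism governs the \emph{number} of critical points, because new ones can only branch off in the directions in which this Hessian is singular.

\subsection*{Contributions}
Our first result, \cref{thm_main}, gives for every $n$ a smooth body $K\subset\R^n$ with
\[
N(K,y)\le C\sqrt n\qquad\text{for all }y\in\R^n .
\]
Thus no linear lower bound holds, even if $y$ may lie outside $K$. The bodies we use are not generic. Our second result, \cref{thm_open}, gives the weaker bound $(2-c)n$ on an open set of bodies that contains real analytic ones.

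An informal example explains the exponent. Take a long thin cigar whose cross sections are scaled copies of a body $K'\subset\R^{n-1}$. A point near the axis lies on the normals of one cross section, and on two more that come from the tips. So one additional dimension costs two normals, and repeating this gives $2n$. We replace the axis by a $D$-dimensional \emph{building block}. It adds only $O(1)$ normals at those inputs which see a cross section, and it has $O(D)$ normals at all other inputs. Stacking $n/D$ blocks gives $O(D+n/D)$ normals, and we take $D\approx\sqrt n$.

We do not compute the constants. In particular, we do not determine the first dimension in which the conjecture fails. We also do not know whether the order $\sqrt n$ is optimal.

\subsection*{Outline}
\Cref{sec_prior} discusses earlier work and \cref{sec_results} states the results. \Cref{sec_hessian} sets up a count of critical points that is stable under perturbations. A local model is constructed in \cref{sec_local} and turned into the building block in \cref{sec_block}. The blocks are stacked in \cref{sec_stack}.

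\section{Comparison to prior results}\label{sec_prior}

The published results we know of are lower bounds, and the conjecture is still listed as such in \cite{Siersma}. We found no upper bound in the literature below the value $2n$ of the ellipsoid.

\subsection{The theorems of Heil and Pardon}
The conjecture is elementary for $n=2$. Heil \cite{Heil} proved it for $n=3$, and Pardon \cite{Pardon} for $n=4$ and $C^{1,1}$ boundaries. For smooth bodies in higher dimensions the known general lower bound is six; see Grebennikov and Panina \cite{GP}, who build on work of Martinez-Maure. Pardon shows that a counterexample would yield a retraction of a ball onto its boundary. \Cref{thm_block}(i) indicates why this is special to low dimensions. It provides functions on a sphere of any dimension, parametrized by the points $v$ of the ball, which have boundedly many critical points and attain their unique minimum at $v$ whenever $|v|=1$.

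\subsection{Nasonov, Panina, and Siersma's bounds for polytopes}
Every convex polytope in $\R^n$ has a point on $2n+2$ normals \cite{NPS}, and for $n>3$ every generic simple polytope has a point on $2n+4$ normals \cite{NP}. This may seem to conflict with our results, since polytopes approximate all convex bodies. There is no conflict, because normals can disappear in a Hausdorff limit. This already happens for the ellipsoid.

\subsection{The condition number of Breiding and Vannieuwenhoven}
At a critical point $x$ of \eqref{P}, the Riemannian Hessian of the objective is
\begin{equation}\label{H}\tag{H}
H_{y,x}=\mathbf 1-S_{y-x},
\end{equation}
where $S$ is the Weingarten map. The formula is classical \cite[\S6]{Milnor}. In \cite{BV} the norm of $H_{y,x}^{-1}$ serves as a condition number. That paper tracks how it changes under a linear map, and shows for low-rank matrices that it is governed by a spectral gap. Spectral gaps also appear in our construction. A linear map with gaps in its spectrum splits one center of curvature of high multiplicity into many separate ones, so that each input sees only boundedly many ill-conditioned directions. All other directions can be eliminated.

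\subsection{Borrowed ideas}
Our local model resembles the wrinkles of Eliashberg and Mishachev \cite{EM}. Without this model, the building block would be a smoothed cyclide of Dupin \cite{Cecil}. The secular equation in \cref{lem_secular} is of the kind studied by Forsythe and Golub \cite{FG}. The use of Kergin interpolation for colliding critical points follows Gass and Stecconi \cite{GS}.

\section{Statement of the main results}\label{sec_results}

We write $\Ball^n\subset\R^n$ for the closed unit ball and $\Sp^{n-1}$ for its boundary. A \emph{smooth body} is a convex body with $C^\infty$ boundary of positive Gauss curvature. Smooth bodies carry the $C^\infty$ topology of their support functions. A constant is \emph{absolute} if it does not depend on any dimension or parameter.

\begin{theorem}\label{thm_main}
There is an absolute constant $C$ such that for every $n\ge2$ some smooth body $K\subset\R^n$ satisfies $N(K,y)\le C\sqrt n$ for all $y\in\R^n$.
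\end{theorem}

\begin{theorem}\label{thm_open}
There is an absolute constant $c>0$ such that for all large $n$ there is an open set of smooth bodies $K\subset\R^n$, containing a real analytic one, with $N(K,y)\le(2-c)n$ for all $y\in\R^n$.
\end{theorem}

Both theorems are proved in \cref{sec_stack} from the following building block. In its statement, $\nu(f)$ is the stable count defined in \cref{sec_hessian}. It bounds the number of critical points of $f$ and of all small perturbations of $f$.

\begin{theorem}\label{thm_block}
There are absolute constants $c_0,c_1\ge2$ with the following property. For every $D\ge4$ there is a real analytic function $G$ on a neighborhood of $\Ball^D$, with positive definite Hessian, such that:
\begin{enumerate}
\item[(i)] for all $v\in\Ball^D$, the function $u\mapsto G(u)-\ip{\nabla G(v)}{u}$ on $\Sp^{D-1}$ has $\nu\le c_0$;
\item[(ii)] for all $y\in\R^{D+1}$, the function $(v,w)\mapsto G(v)-\ip{y}{(v,w)}$ on $\Sp^{D}\subset\R^D\times\R$ has $\nu\le c_1D$.
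\end{enumerate}
\end{theorem}

\section{The Hessian of the distance function and its critical points}\label{sec_hessian}

Let $h\in C^\infty(\Sp^{n-1})$. For a large constant $R$, the function $R+h$ is the support function of a smooth body $K$. The boundary point with outer normal $u$ is $x=(R+h(u))u+\nabla h(u)$. Its normal line contains $y$ if and only if $u$ is a critical point of
\[
h_y(u):=h(u)-\ip yu .
\]
Hence $N(K,y)$ is the number of critical points of $h_y$. At such a point,
\[
\Hess h_y=\big(\Hess h+(R+h)\mathbf 1\big)H_{y,x},
\]
and the first factor is invertible. So $h_y$ degenerates in the same directions as \eqref{H}. From now on we work with arbitrary smooth functions $h$ on the sphere.

\subsection{A stable count}
Let $2\le r\le\infty$, and let $p$ be a critical point of a $C^r$ function $f$ on a manifold. Define $\nu_r(f,p)$ as the supremum of all $N$ for which there are functions $f_i\to f$ in $C^r$ near $p$, each having $N$ distinct critical points that tend to $p$. For a set $Z$, let $\nu_r(f,Z)$ be the sum of these numbers over the critical points in $Z$. We omit $Z$ if it is the whole domain, and we put $\nu=\nu_\infty$.

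Every critical point counts at least once, and a nondegenerate one counts exactly once. Moreover, $\nu\le\nu_r$. The count is unaffected by changes of coordinates and by replacing $f$ with $\alpha f+\beta$, $\alpha\neq0$. The following facts are proved in the appendix.

\begin{lemma}\label{lem_count}
\begin{enumerate}
\item[(a)] If $f_i\to f$ in $C^r$ near a compact set $Z$, then $\nu_r(f_i,Z)\le\nu_r(f,Z)$ for large $i$.
\item[(b)] Suppose that the Hessian of $f(a,b)$ in the variables $a$ is invertible at a critical point $p$, and let $a(b)$ be the local solution of $\partial_af=0$. Then the critical points of $f$ near $p$ correspond bijectively to those of $b\mapsto f(a(b),b)$, and $\nu_r(f,p)$ is at most the corresponding count for that function.
\item[(c)] If $f$ is real analytic near $p$ with Milnor number $\mu<\infty$, then $\nu_r(f,p)\le\mu$ for all $r\ge\mu+2$.
\end{enumerate}
\end{lemma}

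We call the step in (b) \emph{eliminating} $a$. If $f$ is even in $a$ and $p$ lies in $\{a=0\}$, it amounts to restricting $f$ to $\{a=0\}$. The Milnor number in (c) is the multiplicity of $p$ as a complex solution of $\nabla f=0$. On a sphere it equals the multiplicity in the Lagrange system.

\subsection{A secular equation}
The next lemma counts solutions when the directions degenerate one at a time.

\begin{lemma}\label{lem_secular}
Let $a_1,\dots,a_k,b$ be holomorphic near $\omega_0\in\C$, and suppose that at most one $a_j$ vanishes at $\omega_0$. Let $B_j\ne0$ and $y_j$ be constants. Then the total multiplicity of the solutions $(\omega_0,x)$ of
\[
a_j(\omega)x_j=y_j\quad(1\le j\le k),\qquad \sum\nolimits_jB_jx_j^2=b(\omega)
\]
is at most the order of vanishing at $\omega_0$ of $\big(b-\sum_jB_jy_j^2/a_j^2\big)\prod_ja_j^2$.
\end{lemma}

\begin{proof}
We may assume $a_j(\omega_0)\neq0$ for $j>1$. Substituting $x_j=y_j/a_j$ for these $j$ leaves $a_1x_1=y_1$ and $B_1x_1^2=\tilde b$, where $\tilde b=b-\sum_{j>1}B_jy_j^2/a_j^2$. The second equation has a constant leading coefficient in $x_1$. So the total multiplicity over $\omega_0$ is the order of the resultant $B_1y_1^2-a_1^2\tilde b$.
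\end{proof}

\section{Separating the centers of curvature}\label{sec_local}

In this section we construct a function on $\R^m$ that is concave at infinity and convex near the origin, and whose gradient takes each value boundedly often. A radial function of this shape has a whole sphere of critical points. We avoid this by letting the eigenvalues of the Hessian change sign at very different values of the first partial derivative.

For $\xi^2+\sigma>0$ put
\[
\varrho=\sqrt{\xi^2+\sigma},\qquad\omega=\xi/\varrho,\qquad \tau(\xi,\sigma)=\varrho^{3/4}+2\xi\varrho^{-1/4}.
\]
Then
\[
\partial_\xi\tau=\varrho^{-1/4}P(\omega),\qquad \lambda:=2\partial_\sigma\tau=\varrho^{-5/4}Q(\omega),
\]
where $P=2+\frac34\omega-\frac12\omega^2$ and $Q=\frac34-\frac12\omega$. The essential point is that $P$ and $Q$ are both positive on $[-1,1]$.

Let $m\ge3$ and write $\zeta=(\xi,x)\in\R\times\R^{m-1}$. For $\varepsilon>0$ and $0<b\le1$ define
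\[
B=\diag(B_1,\dots,B_{m-1}),\quad B_j=2^{-j}b,\qquad
f(\zeta)=\tau\big(\xi,\varepsilon^2+\ip{Bx}x\big)-\tfrac12|\zeta|^2 .
\]
We view $\varrho$, $\omega$, $\lambda$ and $\tau$ as functions of $\zeta$ through $\sigma=\varepsilon^2+\ip{Bx}x$.

\begin{lemma}\label{lem_model}
There are absolute constants $b$ and $c_*$ such that for all $m$, $\varepsilon$ and $y\in\R^m$ the Milnor numbers of the real critical points of $f-\ip y\cdot$ add up to at most $c_*$.
\end{lemma}

\begin{proof}
With $y=(y_0,\dots,y_{m-1})$, the critical points are the solutions of
\begin{equation}\label{eq_crit}
\varrho^{-1/4}P(\omega)-\xi=y_0,\qquad(\lambda B_j-1)x_j=y_j,\qquad\sigma=\varepsilon^2+\ip{Bx}x .
\end{equation}
We treat three ranges of $\varrho$. All constants in this proof are absolute.

\emph{Large $\varrho$.} We have $|\xi|\le\varrho$, $|\nabla\varrho|\le1$ and $\|\Hess\varrho\|\le1/\varrho$. Fix a smooth function $\vartheta$ that is $0$ on $[0,\frac12]$ and $1$ on $[\frac34,\infty)$. The Hessian of $\vartheta(\varrho/\varrho_1)\tau$ has norm $O(\varrho_1^{-5/4})$ on all of $\R^m$. Choose $\varrho_1$ so that this norm is at most $\frac14$. Near $\{\varrho\ge\varrho_1\}$, $f$ then agrees with a function on $\R^m$ whose Hessian is negative definite. This range contributes at most $1$.

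\emph{Small $\varrho$.} Suppose there is a solution with $\varrho\le\varrho_0$, where $\varrho_0$ is small. Then $y_0$ is large and positive, and at every such solution $t=y_0^4\varrho$ lies in a fixed compact subset of $(0,\infty)$. The first equation of \eqref{eq_crit} becomes
\[
t^{-1/4}P(\omega)-y_0^{-5}t\omega=1 .
\]
In this range it has a unique solution $t=t(\omega)$. The solution is holomorphic on a fixed connected complex neighborhood $\Omega$ of $[-1,1]$, and it tends uniformly to $P^4$ as $y_0\to\infty$. Put
\[
\ell=t^{-5/4}Q,\qquad b_j=y_0^5B_j,\qquad a_j=b_j\ell-1 .
\]
Then $\lambda B_j-1=a_j$ and $\sigma=y_0^{-8}t^2(1-\omega^2)$. For $\Omega$ thin and $\varrho_0$ small, we have $\operatorname{Re}\ell\ge\ell_0>0$ and $|\ell|\le\ell_1$ on $\Omega$. Let
\[
J=\{j : 1/(2\ell_1)\le b_j\le2/\ell_0\}.
\]
The size of $J$ is bounded, because the $b_j$ form a geometric progression of ratio $\frac12$. For $j\notin J$, $|a_j|$ is comparable to $1+b_j$ on $\Omega$. No two $a_j$ have a common zero. By \cref{lem_secular}, it suffices to bound the number of zeros in $[-1,1]$, with multiplicity, of
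\[
\Pi=\Big(t^2(\omega^2-1)+d_0+\sum_j\frac{d_j}{a_j^2}\Big)\prod_{j\in J}a_j^2,
\qquad d_0=y_0^8\varepsilon^2,\quad d_j=y_0^8B_jy_j^2 .
\]
Let $W=1+d_0+\sum_jd_j/(1+b_j)^2$. Then $\Pi/W$ is holomorphic and uniformly bounded on $\Omega$. Fix a compact interval $I\subset\Omega\cap(1,\infty)$ of positive length. The function $\ell$ is close to the nonconstant function $Q/P^5$, so the length of $\ell(I)$ is bounded below. Hence there is a point of $I$ where all $|a_j|$, $j\in J$, are bounded below. At this point all terms in the bracket are nonnegative, so $\Pi/W$ is bounded below. By the theorems of Montel and Hurwitz, functions with these two bounds have a uniformly bounded number of zeros in $[-1,1]$.

\emph{Intermediate $\varrho$.} The set of $(\xi,\sigma)$ with $\sigma\ge0$ and $\varrho_0\le\varrho\le\varrho_1$ is compact. On a fixed complex neighborhood of it, $\lambda$ is bounded. For small $b$ we can therefore solve for all $x_j$, and \eqref{eq_crit} becomes
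\[
\partial_\xi\tau(\xi,\sigma)-\xi=y_0,\qquad \sigma=\sigma_0(1+O(b)),\qquad\text{where }\sigma_0=\varepsilon^2+\sum\nolimits_{j\geq1}B_jy_j^2 .
\]
The error term is holomorphic in $(\xi,\sigma)$. If there is a solution, then $(y_0,\sigma_0)$ lies in a fixed compact set. Without the error term, the real solutions are isolated among the complex ones. Indeed, $\xi\mapsto\partial_\xi\tau(\xi,\sigma_0)-\xi$ is analytic and nonconstant on each component of $\{\xi^2+\sigma_0>0\}$. Multiplicity is conserved under small holomorphic perturbations, so compactness gives a uniform bound once $b$ is small enough.
\end{proof}

From now on $r=c_*+8$. We next make the model exactly quadratic near $0$ and near infinity. Fix piecewise polynomial $C^r$ functions $\chi$ and $\psi$ on $\R$ as follows. The function $\chi$ takes values in $[0,1]$, equals $1$ on $(-\infty,1]$, and vanishes on $[2,\infty)$. The function $\psi$ is convex, with $\psi(t)=0$ for $t\le-\frac12$ and $\psi(t)=t$ for $t\ge\frac12$. For $\delta>0$ and $L^2>9\delta$ put
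\begin{equation}\label{T}\tag{T}
T(\zeta)=\chi\Big(\frac{|\zeta|^2}{L^2}\Big)\tau+\delta\,\chi\Big(\frac{|\zeta|^2}{4\delta}\Big)\psi\Big(\frac{q-f}{\delta}\Big),
\qquad q=\varepsilon^{3/4}+2\varepsilon^{-1/4}\xi+\delta+\tfrac12|\zeta|^2 .
\end{equation}
The first two terms of $q$ are the linear Taylor polynomial of $f$ at $0$.

\begin{lemma}\label{lem_T}
For each $m$ the parameters $\varepsilon,\delta,L$ can be chosen such that the compactly supported function $T$ equals $q+\frac12|\zeta|^2$ near $0$, and
\[
\nu_r\big(T-\tfrac12|\zeta|^2-\ip y\zeta\big)\le c_*+2\qquad\text{for all }y\in\R^m .
\]
\end{lemma}

\begin{proof}
Let $\tilde f=T-\frac12|\zeta|^2$. We have $\Hess f(0)=\frac34\varepsilon^{-5/4}\diag(1,B)-\mathbf 1$. Choose $\varepsilon$ and then $\delta$ so small that $\Hess f\succeq2\cdot\mathbf 1$ on $U=\{|\zeta|^2\le9\delta\}$. On $U$ we then have $q-f\le\delta-\frac12|\zeta|^2$, so the factor $\psi$ in \eqref{T} vanishes for $3\delta\le|\zeta|^2\le9\delta$. Thus $\tilde f=f+\delta\psi((q-f)/\delta)$ on $U$. This equals $q$ near $0$, and its Hessian is at least $(1-\psi')\Hess f+\psi'\mathbf 1\succeq\mathbf 1$. So $U$ contributes at most $1$.

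Now take $L$ large. Then $\{\varrho\le\varrho_1\}\subset\{|\zeta|<L\}$. Since $\vartheta(\varrho/\varrho_1)\tau$ has bounded gradient, its product with $\chi(|\zeta|^2/L^2)$ has a Hessian of norm at most $\frac12$. So $\{\varrho\ge\varrho_1\}\setminus U$ contributes at most $1$. Elsewhere $\tilde f=f$, and we apply \cref{lem_model} and \cref{lem_count}(c).
\end{proof}

\section{The building block}\label{sec_block}

We now prove \cref{thm_block}. Let $m=D-1$, and let $T$ be as in \cref{lem_T}. We first obtain property (i) for a convex $C^r$ function. Then we make this function algebraic of bounded degree, which leads to property (ii).

\subsection{Inputs in the image of the gradient}
For $z\in\R^m$ put $\widehat T(z)=|z|^2T(z/|z|^2)$. This function vanishes for $|z|\le\rho$, for some $\rho>0$. For large $|z|$ it equals $T(0)|z|^2+2\varepsilon^{-1/4}z_1+1$. In particular its Hessian is bounded. Let
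\[
F(z)=\tfrac12|z|^2+\widehat T(\eta z).
\]
For small $\eta>0$ we have $\frac12\mathbf 1\preceq\Hess F\preceq2\cdot\mathbf 1$, and there are numbers $0<\alpha<2$, $\beta$ and $Z$ with
\begin{equation}\label{eq_Finf}
F(z)=\tfrac\alpha2|z|^2+\beta z_1+1\qquad\text{for }|z|\ge Z/2 .
\end{equation}
The Legendre transform $F^*(y)=\max_z(\ip yz-F(z))$ satisfies $\frac14|y|^2\le F^*(y)\le|y|^2$. We put
\[
E_y(z)=F(z)-\ip yz+F^*(y).
\]

\begin{lemma}\label{lem_E}
If $\eta$ is small, then $\nu_r\big(E_y/(1+|z|^2)\big)\le c_*+4$ for all $y\in\R^m$.
\end{lemma}

\begin{proof}
For $|z|<\rho/\eta$ the function is $(\frac12|z|^2-\ip yz+F^*(y))/(1+|z|^2)$. Under stereographic projection this is an affine function on $\Sp^m$. It is not constant, because $F^*(0)=0$. So this region contributes at most $2$.

On the remaining region we use the coordinate $\zeta=z/(\eta|z|^2)$, which satisfies $|\zeta|\le1/\rho$. After subtracting $\frac12$ and dividing by $\eta^2$, the function is
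\[
\frac{T(\zeta)-\ip{y/\eta}\zeta+(F^*(y)-\frac12)|\zeta|^2}{1+\eta^2|\zeta|^2}.
\]
Suppose that its count exceeds $c_*+2$ along a sequence of pairs $(\eta,y)$ with $\eta\to0$. Put $\Lambda=|y|/\eta+|F^*(y)-\frac12|$ and pass to a subsequence. If $\Lambda$ is bounded, then $F^*(y)\to0$, and the limit is one of the functions in \cref{lem_T}. If $\Lambda\to\infty$, we divide by $\Lambda$. The limit is then a nonzero function of the form $\kappa|\zeta|^2-\ip{y_\infty}\zeta$, which has $\nu_r\le1$. Both cases contradict \cref{lem_count}(a).
\end{proof}

Fix such an $\eta$. Write $v=(v_0,v')\in\R\times\R^m$, and for $p>1$ define
\begin{equation}\label{G}\tag{G}
G_p(v)=(p-v_0)\,F(z(v)),\qquad z(v)=\frac{v'}{p-v_0}.
\end{equation}
This is the perspective of a convex function, so it is convex on $\{v_0<p\}$.

\begin{proposition}\label{prop_image}
If $p$ is close to $1$, then for all $v\in\Ball^D$ the function $G_p-\ip{\nabla G_p(v)}\cdot$ on $\Sp^{D-1}$ has $\nu_r\le c_0:=c_*+11$.
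\end{proposition}

\begin{proof}
Put $e=p^2-1$ and $y=\nabla F(z(v))$. On $\Ball^D$ we have $|z(v)|^2\le1/e$, and hence
\begin{equation}\label{eq_range}
eF^*(y)\le e|y|^2\le4 .
\end{equation}
Differentiating \eqref{G} gives $\nabla G_p(v)=(F^*(y),y)$. Up to a constant, the function in question is therefore
\[
\varphi(u)=(p-u_0)\,E_y(z(u)),\qquad u\in\Sp^{D-1}.
\]

\emph{The region $|z(u)|\ge Z$.} By \eqref{eq_Finf} and $|u'|^2=1-u_0^2$, here $\varphi$ equals $k(u_0)+\ip d{u'}$ up to a constant, where $d=(\beta,0,\dots,0)-y$ and
\[
k(u_0)=-\frac{\alpha e}{2(p-u_0)}-\Big(1+F^*(y)-\frac\alpha2\Big)u_0 .
\]
We count the critical points of this expression on the whole sphere. They satisfy $(k'(u_0),d)=tu$, and $t\neq0$ because $k'<0$. So they lie on one great circle $u=(\cos\theta,o\sin\theta)$, where $o$ is a unit vector with $d=|d|o$. The Hessian normal to this circle is $-t\mathbf 1$, so we can eliminate the normal directions. The derivative along the circle is $-k'(\cos\theta)\sin\theta+|d|\cos\theta$. Its product with $(p-\cos\theta)^2$ is a nonzero trigonometric polynomial of degree at most $3$. This region contributes at most $6$.

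\emph{The region $|z(u)|\le Z$.} For $p$ near $1$ it consists of two caps, and $z$ is a coordinate on each. On these caps $p-u_0$ equals
\[
\omega_+=\frac{p+\sqrt{1-e|z|^2}}{1+|z|^2}\qquad\text{and}\qquad\omega_-=\frac{e}{p+\sqrt{1-e|z|^2}},
\]
respectively. Consider any sequence of pairs $(p,y)$ with $p\to1$ and \eqref{eq_range}. We pass to subsequences and use \cref{lem_count}(a).

Suppose that $y$ converges. Then $\omega_+E_y$ tends to twice a function from \cref{lem_E}. The function $(p+1)e^{-1}\omega_-E_y=(1+O(e))E_y$ tends to one with positive definite Hessian. The two caps contribute at most $(c_*+4)+1$.

Suppose that $|y|\to\infty$. Then $\omega_+E_y/F^*(y)$ tends to $2/(1+|z|^2)$, which has $\nu_r=1$. By \eqref{eq_range}, $\big((1+O(e))E_y-F^*(y)\big)/|y|$ tends to a nonzero linear function. The two caps contribute at most $1$.
\end{proof}

\subsection{An algebraic function of bounded degree}\label{sec_nash}
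Write $v=(v_0,v_1,x)$ with $x\in\R^{D-2}$. Formula \eqref{T} involves $\zeta$ only through $\xi$, $|\zeta|^2$ and $\ip{Bx}x$. It follows that
\[
G_p(v)=\Theta\big(v_0,v_1,|x|^2,s;\ \varepsilon,\delta,L,\eta,p\big),\qquad s=\ip{Bx}x .
\]
Here $\Theta$ is a semialgebraic $C^r$ function on an open semialgebraic subset of $\R^9$, and it \emph{does not depend on $D$}. At the points that come from $\Ball^D$ we have $\partial_s\Theta\ge0$. Indeed, the derivative of \eqref{T} with respect to $\ip{Bx}x$ is
\[
\big(\chi(|\zeta|^2/L^2)-\chi(|\zeta|^2/4\delta)\,\psi'\big)\,\partial_\sigma\tau\ge0 .
\]

Recall that a \emph{Nash function} is a real analytic semialgebraic function. We use Shiota's approximation theorem \cite{Shiota}. It states that if $\Theta$ is a semialgebraic $C^r$ function on an open semialgebraic set, $r<\infty$, and $\epsilon$ is a positive continuous semialgebraic function on that set, then there is a Nash function $\tilde\Theta$ with $|\partial^\alpha(\tilde\Theta-\Theta)|<\epsilon$ for all $|\alpha|\le r$. We apply it once, with $\epsilon>0$ as a tenth variable. This gives a single semialgebraic family of arbitrarily good analytic approximations.

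Now add a small positive multiple of $|v|^2+s$ to $G_p$, and then replace $\Theta$ by a sufficiently good member of this family. We obtain a function
\[
G(v)=R(v_0,v_1,|x|^2,\ip{Bx}x)
\]
with $R$ Nash, and with $\Hess G\succ0$ and $\partial_sR>0$ on $\Ball^D$. It satisfies \cref{thm_block}(i), by \cref{prop_image}, \cref{lem_count}(a) and the compactness of $\Ball^D$.

All of this persists if we slightly change the $B_j$, and add to $R$ a small polynomial of degree at most $8$ in each one of its four variables. Let $\pi$ denote the list of the $B_j$ and the coefficients of these four polynomials. The resulting functions $R$ still belong to one semialgebraic family that is independent of $D$.

\subsection{Arbitrary inputs}
On $\Sp^D$ write $u=(a,x)$ with $a=(v_0,v_1,w)\in\R^3$. Then $G=\widehat R(a,s)$, where $\widehat R(a,s)=R(v_0,v_1,1-|a|^2,s)$. We extend everything holomorphically to a thin neighborhood of $\Sp^D$ in the complex quadric. In this subsection $|\cdot|^2$ means the sum of the squares. The function $\beta:=2\partial_s\widehat R$ has no zeros on this neighborhood, so we can write the Lagrange multiplier as $\beta\theta$. For $y=(y_a,y_1,\dots,y_{D-2})$, the critical points of $G-\ip y\cdot$ are given by
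\begin{equation}\label{eq_lagrange}
\nabla_a\widehat R=y_a+\beta\theta a,\qquad\beta\,(B_j-\theta)\,x_j=y_j .
\end{equation}

\begin{lemma}\label{lem_isolated}
For almost all real $\pi$ near the given one, and for all $y$, the complex critical points in this neighborhood are isolated.
\end{lemma}

\begin{proof}
Consider the complex triples $(\pi,y,u)$ for which $u$ is a nonisolated critical point. They form an analytic set, by the Cartan--Remmert theorem on fiber dimension \cite[Chapter V]{Loj}. Suppose that the projection to $\pi$ has deficient generic rank on every component of this set. Then its image lies in countably many complex submanifolds of positive codimension, and the lemma follows.

Otherwise we apply the constant rank theorem at a generic point of a component of full rank. On an open set of $\pi$, it gives holomorphic maps $y(\pi)$ and $u(\pi,t)$ such that $t\mapsto u(\pi,t)$ is a nonconstant curve of critical points for $(\pi,y(\pi))$. The critical value does not depend on $t$. Neither does its derivative with respect to $\pi$, which is $\partial_\pi G(u)-\ip{\partial_\pi y}u$.

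Fix $\pi$, and let $A$ be the space of restrictions of affine functions of $u$ to the curve. We have just shown that $A$ contains
\[
\beta x_j^2\quad\text{for all }j,\qquad\text{and}\qquad1,\phi,\dots,\phi^8\quad\text{for }\phi=v_0,\ v_1,\ |x|^2,\ s .
\]
We claim that $\dim A\le8$. If $\theta$ is constant on the curve, then by \eqref{eq_lagrange} all $x_j$ but at most one are multiples of $1/\beta$, so $\dim A\le6$. If $\theta$ is not constant, then $x_j=y_j/(\beta(B_j-\theta))$ for all $j$. Modulo the span of the functions $1/(B_j-\theta)$, the space $\beta A$ has dimension at most $4$. It contains the functions $y_j^2/(B_j-\theta)^2$, and the nonzero ones are independent modulo that span. So at most four $y_j$ are nonzero, and $\dim A\le4+4$.

Consequently $v_0$, $v_1$, $|x|^2$ and $s$ are constant on the curve, and so are $a$ and $\beta$. If $\theta$ is constant, then all $x_j$ but at most one are constant, and so is the last one since $|x|^2$ is. If $\theta$ is not constant, then the constancy of $\sum_jy_j^2/(B_j-\theta)^2$ forces all $y_j$, hence $x$, to vanish. In both cases the curve is constant, a contradiction.
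\end{proof}

\begin{proof}[Proof of \cref{thm_block}]
Choose $\pi$ as in \cref{lem_isolated}. It remains to prove (ii). Since $\widehat R$ belongs to a fixed semialgebraic family, it satisfies an irreducible polynomial equation $M(a,s,\widehat R)=0$ whose degree is bounded by an absolute constant. Call the last variable of $M$ $\rho$. The function $M_\rho(a,s,\widehat R)$ does not vanish identically on the quadric, because $u\mapsto(a,s)$ is generically a submersion.

Fix a real $y$ and move it to a generic complex point nearby. A real critical point with Milnor number $\mu$ splits into $\mu$ isolated complex critical points. By genericity all $y_j$ are now nonzero. Moreover $M_\rho\ne0$ at these points, since the inputs with a critical point on a given hypersurface of the quadric form a family of dimension at most $D$. By \eqref{eq_lagrange}, each of these points gives a solution $(a,s,\rho,\beta,\theta,S_1,S_2)\in\C^9$ of the seven equations
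\begin{gather*}
M=0,\qquad\nabla_aM+M_\rho\,(y_a+\beta\theta a)=0,\qquad2M_s+\beta M_\rho=0,\\
S_1=\beta^2(1-|a|^2),\qquad S_2=\beta^2s,
\end{gather*}
for which $(\theta,S_1,S_2)$ lies on the rational curve
\[
S_1=\sum_j\frac{y_j^2}{(B_j-\theta)^2},\qquad S_2=\sum_j\frac{B_jy_j^2}{(B_j-\theta)^2}.
\]
Conversely, near such a solution the formula $x_j=y_j/(\beta(B_j-\theta))$ identifies solutions with critical points. So distinct critical points give distinct isolated solutions.

The seven equations have bounded degree, and the curve has degree at most $2D$. By the B\'ezout inequality \cite{Heintz}, an intersection of affine varieties has at most as many irreducible components as the product of their degrees. Hence the Milnor numbers of the real critical points add up to at most $c_1D$, with $c_1$ absolute. \Cref{lem_count}(c) completes the proof.
\end{proof}

\section{Stacking the building blocks}\label{sec_stack}

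Let $G$ be as in \cref{thm_block}, let $k\ge2$, and write the points of $\Sp^{D+k-1}$ as $(v,w)\in\R^D\times\R^k$. For $y=(y',y'')$ consider
\[
f_y(v,w)=G(v)-\ip{y'}v-\ip{y''}w .
\]
Call $y$ \emph{special} if $y''=0$ and $y'=\nabla G(v_*)$ for some $v_*\in\Ball^D$. By strict convexity, $v_*$ is then unique. In terms of the example in the introduction, the special inputs are those that see a cross section.

\begin{lemma}\label{lem_special}
If $y$ is not special, then $\nu(f_y)\le c_1D$. If $y$ is special, then the critical points of $f_y$ outside $\Sigma=\{v=v_*\}$ have total count $\nu\le c_0$.
\end{lemma}

\begin{proof}
The critical points satisfy $\nabla G(v)-y'=tv$ and $-y''=tw$. The multiplier $t$ vanishes only if $y$ is special and $v=v_*$. If $t\ne0$, then $w$ lies on a fixed line containing $y''$, and $w=0$ if $y''=0$. The Hessian in the remaining $w$-directions is $-t\mathbf 1$. Eliminating these directions reduces the first claim to \cref{thm_block}(ii) and the second to \cref{thm_block}(i).
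\end{proof}

\subsection{Quadratic cross sections}
One block already gives the stable result.

\begin{proof}[Proof of \cref{thm_open}]
Let $h=G(v)+\frac\varepsilon2\sum_{j=1}^kjw_j^2$. We claim that for small $\varepsilon>0$,
\begin{equation}\label{eq_open}
\nu(h_y)\le\max\{c_1D,\ 2k+c_0+1\}\qquad\text{for all }y .
\end{equation}
Consider a sequence of pairs $(\varepsilon,y)$ with $\varepsilon\to0$. If $|y|\to\infty$, the count is eventually $2$. By \cref{lem_count,lem_special}, we may therefore assume that $y$ tends to a special point, and it suffices to count the critical points that tend to $\Sigma$.

For these points the multiplier $t$ tends to $0$, so $\nabla G(v)-y'=tv$ determines an analytic function $v=v(t)$. The remaining equations are
\[
(\varepsilon j-t)w_j=y''_j,\qquad|w|^2=b(t):=1-|v(t)|^2 .
\]
The function in \cref{lem_secular} converges on a complex disc to $t^{2k}b_\infty(t)$, where $b_\infty$ is the limit of $b$. If $b_\infty(0)=0$, then $|v_*|=1$ and $b_\infty'(0)=-2\ip{v_*}{\Hess G(v_*)^{-1}v_*}\ne0$. So the count near $\Sigma$ is at most $2k+1$, and \eqref{eq_open} follows.

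Take $D=\lfloor2n/(c_1+2)\rfloor$ and $k=n-D$. Then the bound in \eqref{eq_open} is at most $2n-2D+c_0+1$. The function $h$ is real analytic. For large $|y|$ the count is $2$, uniformly near $h$. So by \cref{lem_count}(a) and compactness, \eqref{eq_open} holds on a neighborhood of $h$.
\end{proof}

\subsection{Arbitrary cross sections}
When $|v_*|=1$, the sphere $\Sigma$ collapses to a point, and a general perturbation can create about $2k$ critical points there. To iterate, we therefore allow only a restricted class of perturbations.

Call $g\in C^\infty(\Sp^{k-1})$ \emph{$N$-sparse} if the following holds. Whenever $o_i$ are unit vectors and $\Phi_i\in C^\infty(\R^2)$ converge locally in $C^\infty$ to a nonzero linear function, the function
\[
u\mapsto\Phi_i\big(g(u),\ip{o_i}u\big)
\]
has at most $N$ critical points for all large $i$. Only the values of $\Phi_i$ near the rectangle $g(\Sp^{k-1})\times[-1,1]$ matter, so it is enough to define $\Phi_i$ there.

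If $g$ is $N$-sparse, then every $g_y$ has at most $N$ critical points, and in particular $N\ge2$. Conversely, if $\nu(g_y)\le N$ for all $y$, then $g$ is $N$-sparse by \cref{lem_count}(a).

\begin{proposition}\label{prop_stack}
If there is an $N$-sparse function $g$ on $\Sp^{k-1}$, then there is an $N'$-sparse function on $\Sp^{D+k-1}$, where $N'=\max\{c_1D,\ N+c_0+1\}$.
\end{proposition}

\begin{proof}
Adding a linear function to $G$ does not affect \cref{thm_block}. By adding a large one, we may assume that $G(v)$ has $\nu=2$ on $\Sp^{D+k-1}$. Put
\[
\phi(\varrho)=\exp(-1/\varrho^2),\qquad\gamma(w)=\phi(|w|)\,g(w/|w|),\qquad h^\varepsilon=G(v)+\varepsilon\gamma(w).
\]
The function $\gamma$ is smooth and vanishes to infinite order at $0$. We claim that $h^\varepsilon$ is $N'$-sparse for small $\varepsilon>0$.

Suppose not. By a diagonal argument, there are positive $\varepsilon_i\to0$, convergent unit vectors $e_i$, and functions $\Phi_i$ tending to a nonzero linear function, such that each $f_i=\Phi_i(h^{\varepsilon_i},\ip{e_i}\cdot)$ has more than $N'$ critical points. We pass to subsequences without further notice.

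If one coefficient of $\lim\Phi_i$ vanishes, then $\lim f_i$ has $\nu=2$, which is impossible. So after rescaling, $f_i\to f_y$ for some $y$. By \cref{lem_special}, $y$ is special, and it suffices to show that at most $N+1$ critical points of $f_i$ tend to $\Sigma$. We can write
\[
f_i=S_i\big(v,\ \beta_i\ip{o_i}w,\ \varepsilon_i\gamma(w)\big),\qquad S_i(v,b,c)\to\Gamma(v)-b+c .
\]
Here $o_i\in\R^k$ are unit vectors, $0\le\beta_i\to0$, and $\Gamma=G-\ip{y'}\cdot$ has a nondegenerate minimum at $v_*$. Limits of functions are in $C^\infty$ on compact sets.

\emph{Case 1: $|v_*|<1$.} Write $w=\varrho(v)u$, with $\varrho(v)=\sqrt{1-|v|^2}$ and $u\in\Sp^{k-1}$. For bounded $(a,b)$, the function
\[
v\mapsto S_i\big(v,\ \beta_i\varrho(v)b,\ \varepsilon_i\phi(\varrho(v))a\big)
\]
has a unique critical point near $v_*$, and it tends to $v_*$ in $C^\infty$ as a function of $(a,b)$. Let $\Psi_i(a,b)$ be the critical value. Eliminating $v$ identifies the critical points of $f_i$ near $\Sigma$ with those of $\Psi_i(g(u),\ip{o_i}u)$. Differentiating the critical value gives
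\begin{equation}\label{eq_Psi}
\partial_a\Psi_i=A_i(1+o(1)),\qquad\partial_b\Psi_i=-A'_i(1+o(1))
\end{equation}
in $C^\infty$, with constants $A_i=\varepsilon_i\phi(\varrho(v_*))>0$ and $A_i'=\beta_i\varrho(v_*)\ge0$. Hence $(\Psi_i-\Psi_i(0))/(A_i+A'_i)$ tends to a nonzero linear function. As $g$ is $N$-sparse, there are at most $N$ critical points near $\Sigma$.

\emph{Case 2: $|v_*|=1$.} Write $v=\sqrt{1-s}\,\theta$ with $\theta\in\Sp^{D-1}$. On the sphere we have $s=|w|^2$. The Hessian of $\Gamma$ in $(s,\theta)$ is positive definite at $v_*$, so we can eliminate $\theta$. It remains to count the critical points tending to $w=0$ of
\[
\varphi_i(w)=R_i\big(|w|^2,\ \beta_i\ip{o_i}w,\ \varepsilon_i\gamma(w)\big),\qquad R_i(s,b,c)\to R(s)-b+c,
\]
where $R'(0)=0$ and $\kappa:=R''(0)>0$. Let $s_i\to0$ be the zero of $\partial_sR_i(\cdot,0,0)$, and put $\rho_i=\max\{|s_i|^{1/2},\beta_i^{1/3}\}$. For small $|w|\ge\rho_i$,
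\[
\ip{\nabla\varphi_i(w)}w\ge\kappa|w|^2(|w|^2-s_i)-O(\beta_i|w|)-O(|w|^5).
\]
So the critical points in question satisfy $|w|=O(\rho_i)$. If $\rho_i=0$, there is at most one. Otherwise we rescale:
\[
\rho_i^{-4}\big(\varphi_i(\rho_iW)-R_i(s_i,0,0)\big)\to\tfrac\kappa2(|W|^2-\sigma)^2-\beta\ip oW,\qquad\max\{|\sigma|,\beta\}=1 .
\]
If $\beta>0$, the critical points of the limit lie on the line $\R o$, and the Hessian normal to this line is $2\kappa(|W|^2-\sigma)\mathbf 1\ne0$. On the line the limit is a quartic polynomial, so $\nu\le3\le N+1$. If $\beta=0$ and $\sigma=-1$, then $\nu=1$.

There remains the case $\beta=0$ and $\sigma=1$, in which $s_i=\rho_i^2$ for large $i$. The critical set of the limit consists of the nondegenerate point $0$ and the unit sphere. Near the sphere, write $w=\varrho u$ and eliminate $\varrho$ from $R_i(\varrho^2,\beta_i\varrho b,\varepsilon_i\phi(\varrho)a)$. By the implicit function theorem in the variable $\varrho/\rho_i$, the critical radius is
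\[
\varrho_i(a,b)=\rho_i\big(1+O(\beta_i\rho_i^{-3}+\rho_i^3)\big).
\]
This estimate and the following ones hold in $C^\infty$ in $(a,b)$. The critical value $\Psi_i$ satisfies
\[
\partial_a\Psi_i=\varepsilon_i\phi(\varrho_i)(1+o(1)),\qquad\partial_b\Psi_i=-\beta_i\rho_i(1+o(1)).
\]
If $\beta_i\le\rho_i^6$, then $\varrho_i^{-2}-\rho_i^{-2}=O(\rho_i)$. So $\phi(\varrho_i)/\phi(\rho_i)\to1$, and \eqref{eq_Psi} holds with $A_i=\varepsilon_i\phi(\rho_i)$ and $A_i'=\beta_i\rho_i$. If $\beta_i>\rho_i^6$, then $\phi(\varrho_i)=o(\beta_i\rho_i)$, and $(\Psi_i-\Psi_i(0))/(\beta_i\rho_i)$ tends to $-b$. In both situations $\Psi_i(g(u),\ip{o_i}u)$ has at most $N$ critical points. Together with the one near $W=0$, this gives at most $N+1$.
\end{proof}

We can now prove the main theorem.

\begin{proof}[Proof of \cref{thm_main}]
For $n<16$ take an ellipsoid with distinct axes. Otherwise let $D=\lceil\sqrt n\,\rceil$, and write $n=k+\ell D$ with $5\le k\le D+4$ and $0\le\ell\le\sqrt n$. By \cref{thm_block}(ii) in dimension $k-1$, there is a $c_1(D+3)$-sparse function on $\Sp^{k-1}$. Applying \cref{prop_stack} $\ell$ times gives an $N$-sparse function $h$ on $\Sp^{n-1}$ with
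\[
N=c_1(D+3)+(c_0+1)\ell\le C\sqrt n .
\]
For large $R$, the smooth body with support function $R+h$ satisfies $N(K,y)\le N$ for all $y\in\R^n$.
\end{proof}

\begin{remark}
Rescaling by $1/R$ shows that the bodies in \cref{thm_main,thm_open} can be taken arbitrarily $C^\infty$-close to the unit ball.
\end{remark}

\appendix
\section{Proof of \cref{lem_count}}

(a) Suppose that $\nu_r(f_i,Z)\ge N$ for infinitely many $i$. Using cutoff functions, we can perturb these $f_i$ so that they still converge to $f$ and have $N$ distinct critical points within distance $1/i$ of $Z$. Along a subsequence these points converge to critical points of $f$ in $Z$. Hence $\nu_r(f,Z)\ge N$.

(b) The bijection follows from the implicit function theorem. If $f_i\to f$ in $C^r$, then the solutions $a_i(b)$ converge in $C^{r-1}$ on a fixed neighborhood. The gradient of $f_i(a_i(b),b)$ is $(\partial_bf_i)(a_i(b),b)$, so these functions converge in $C^r$. This gives the inequality.

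(c) We use Kergin interpolation \cite{Kergin}. Given $\mu+1$ points in a convex open set, it maps each $C^\mu$ function to a polynomial of degree at most $\mu$ with the same values at the points. It is jointly continuous in the points and the function. If all points coincide, it gives the Taylor polynomial.

Suppose that $f_i\to f$ have $\mu+1$ distinct critical points tending to $p$. Among the polynomials of degree at most $\mu$, those that vanish at these points form a subspace $V_i$ of codimension $\mu+1$. We may assume that $V_i\to V$ in the Grassmannian. For any polynomials $q_j$, the interpolant of $\sum_jq_j\partial_jf_i$ lies in $V_i$. So the Taylor polynomial of $\sum_jq_j\partial_jf$ at $p$ lies in $V$. But these Taylor polynomials form a subspace of codimension at most $\mu$, because the local Jacobian ideal has codimension $\mu$. This is a contradiction.\qed

\end{document}
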